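\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\Cp}{\mathbb{C}_p}
\newcommand{\Gm}{\mathbb{G}_\mathrm{m}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\frp}{\mathfrak{p}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\Spa}{\mathrm{Spa}}
\newcommand{\Spv}{\mathrm{Sp}}
\newcommand{\rig}{\mathrm{rig}}
\newcommand{\lt}{\mathrm{lt}}
\newcommand{\Nor}{\mathrm{N}}

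\begin{document}

\title[Properness of the adic Hilbert eigenvariety]{Properness of the adic Hilbert eigenvariety in all characteristics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be any totally real number field and $p$ any prime. We show that the adic Hilbert eigenvariety of Andreatta-Iovita-Pilloni is proper at every weight of characteristic zero, and at every weight of characteristic $p$ which has infinite order at each prime above $p$. For sufficiently divisible tame level, it is proper at no other weight. Away from a thin set of weights we prove more: locally on the space of Galois determinants, the eigenvariety is a disjoint union of finite pieces.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix a prime number $p$. An eigenvariety parametrizes $p$-adic systems of Hecke eigenvalues of finite slope, and it maps to a weight space with infinite degree. Coleman-Mazur \cite{CM} asked whether a family on the eigencurve, parametrized by a punctured disc, can acquire infinite slope at the puncture. Following Buzzard-Calegari \cite{BuzCal}, one calls an eigenvariety proper if this never happens.

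The eigencurve is proper. This is due to Buzzard-Calegari \cite{BuzCal} for $p=2$ and tame level one, to Calegari \cite{Cal} at integral weights, and to Diao-Liu \cite{DL} in general; Ye \cite{Ye} gave a second proof. For the cuspidal eigenvariety of a totally real field $F$ \cite{AIP1}, Hattori \cite{Hat} proved properness at integral weights when $p$ is odd and unramified in $F$ with residue degrees at most two, and a weaker statement for $p=2$. Recently Zhu \cite{Zhu} treated discs over finite extensions of $\bQ_p$ for arbitrary $F$ and $p$. His theorem is unconditional if $F$ has one prime above $p$, and otherwise requires certain Sen polynomials not to vanish along the disc.

The Hilbert eigenvariety is the characteristic zero part of an adic space of mixed characteristic \cite{AIP2}, for which the same question can be asked. For odd $p$, Bellovin \cite{Bel2} adapted the argument of Diao-Liu to prove that the adic eigencurve is proper at the boundary $p=0$, in a framework which also covers certain unitary and Hilbert eigenvarieties. When $F\neq\bQ$ there are moreover punctured discs of varying weight lying entirely in characteristic $p$, where the de Rham periods used in \cite{DL,Zhu} do not exist. In this paper we treat all of these cases, for arbitrary $F$ and $p$.

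We need some notation to state the results. Let $N\geq 4$ be prime to $p$ and put $\Lambda=\bZ_p[[(\cO_F\otimes\bZ_p)^\times\times\bZ_p^\times]]$. A point of $\Spa(\Lambda)$ gives a pair of characters $(\nu,w)$, and we put $\kappa(x)=\nu(x)^2w(\Nor_{F/\bQ}(x))$. Let $\cW^G\subseteq\Spa(\Lambda)$ be the open locus where $p\neq 0$ or $\kappa$ has infinite order. Let $\cE\to\cW^G$ be the adic cuspidal eigenvariety of tame level $N$.

Let $\frp\mid p$. We say that a weight with values in an algebraically closed field $L$ is \emph{special at $\frp$} in the following two cases.
\begin{itemize}
\item $L$ has characteristic $p$, and $\kappa$ has finite order on $\cO_{F_\frp}^\times$.
\item $L$ has characteristic zero, $\kappa(x)=\prod_\sigma\sigma(x)^{k_\sigma}$ for $x\in\cO_{F_\frp}^\times$ near $1$, and $\sum_{\sigma\mid\tau}k_\sigma\in\bQ_p$ for every embedding $\tau$ into $L$ of the maximal unramified subfield of $F_\frp$.
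\end{itemize}
A weight is \emph{special} if it is special at some $\frp\mid p$. It is \emph{degenerate} if it is special and of characteristic $p$.

\begin{thm}[Theorem \ref{main}]\label{intromain}
Let $Y$ be a normal rigid analytic variety over an algebraically closed complete field of characteristic $0$ or $p$, or a normal pseudorigid space. Let $Y_0\subset Y$ be a nowhere dense closed analytic subset. Consider a commutative diagram
\begin{equation}\label{diagram}
\begin{gathered}
\xymatrix{
Y\setminus Y_0\ar[r]^-{\Phi}\ar[d]&\cE\ar[d]\\
Y\ar[r]_-{\Psi}\ar@{.>}[ur]&\cW^G.
}
\end{gathered}
\end{equation}
If $\Psi(Y_0)$ contains no degenerate weight, then the dotted arrow exists and is unique.
\end{thm}

For a disc of characteristic zero, this gives the theorems of Hattori and Zhu with all their hypotheses removed. If $F$ has one prime above $p$, there are no degenerate weights and the whole adic eigenvariety is proper. In general the condition is optimal: for sufficiently divisible $N$, the extension property fails at every degenerate weight (Proposition \ref{sharp}).

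At non-special weights, we deduce Theorem \ref{intromain} from a statement about properness in the usual sense. Let $\cX$ be the product of $\cW^G$ with the formal scheme of two-dimensional determinants \cite{Che} of the Galois group of $F$ unramified outside $Np\infty$. Giving $\cE$ its reduced structure, we have a morphism $\Pi:\cE\to\cX$.

\begin{thm}[Theorem \ref{finite}]\label{introfinite}
Every point of $\cX$ of non-special weight has an open neighborhood $\cU$ such that $\Pi^{-1}(\cU)$ is a disjoint union of countably many open and closed subspaces, each finite over $\cU$.
\end{thm}

Thus the slope is bounded on every connected family over $\cU$, whatever the shape of its base. Decompositions into pieces which are finite over the weight space itself are given, near the boundary, by the halo theorems for $F=\bQ$ \cite{LWX} and for totally split $p$ \cite{RZ}. We do not know whether $\cX$ can be replaced by $\cW^G$ in Theorem \ref{introfinite}, and we do not claim that theorem at special weights.

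Let us outline the proof. As in Kisin's work \cite{Kis}, a point of $\cE$ gives a vector $e$ in a $(\varphi,\Gamma)$-module $D$ of rank two which is $\Gamma$-invariant and a Frobenius eigenvector. We show that, near a given point of $\cX$, one coordinate of $e$ has no zero on a fixed annulus, however large the slope may be. The winding number of this coordinate is then locally constant, and it controls the slope. The zeros are excluded by proving that $\gamma-1$ is invertible on $\det D^{-1}$ over that annulus. In characteristic zero, this comes from a residue computation. In characteristic $p$ the coefficients admit no Sen theory, so we untilt the period ring instead. The weight then acquires a Sen weight, which is a function on the Fargues-Fontaine curve of the coefficient field, and this function is non-zero for non-degenerate weights. Special weights of characteristic zero are handled by a separate growth estimate.

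The paper is organized as follows. Section \ref{SecLem} contains two general lemmata on $(\varphi,\Gamma)$-modules, and Section \ref{SecChar} treats modules of rank one. In Section \ref{SecWind} we construct the winding number. Section \ref{SecDisc} deals with discs of characteristic zero. In Section \ref{SecEV} we recall the eigenvariety, and in Section \ref{SecMain} we prove the main results.

\section{Lemmata on $(\varphi,\Gamma)$-modules}\label{SecLem}

\subsection{Notation}

The letter $L$ always denotes a complete non-archimedean field with a continuous map $\bZ_p\to L$. A pseudoaffinoid algebra is a complete Tate $\bZ_p$-algebra with a ring of definition formally of finite type, and a pseudorigid space is locally the adic spectrum of one. Such algebras are Noetherian and Jacobson, and their residue fields at maximal ideals are local fields \cite[\S 2.2]{JN}.

Let $R$ be pseudoaffinoid, with a fixed pseudo-uniformizer $u$. We write $\cM(R)$ for its compact Hausdorff space of rank one points and $\cH(z)$ for the completed residue field at $z$. Valuations are normalized by $v(u)=1$ and $|\cdot|=p^{-v}$. Until Section \ref{SecEV}, topological terms refer to spaces of rank one points, and $\cM(R)\times\Gm$ denotes this space for $\mathbb{G}_{\mathrm{m},R}$. To \emph{shrink} means to pass to a rational neighborhood of a given point. We write $\log_p$ for the real logarithm to the base $p$.

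Let $K/\bQ_p$ be a finite extension with maximal unramified subfield $K_0$, absolute Galois group $G_K$, inertia group $I_K$ and cyclotomic character $\chi$. Let $\bF_q((\bar\pi_K))$ be the field of norms of $K(\mu_{p^\infty})/K$, and let $X=\pi_K$ be the usual lift of $\bar\pi_K$. Suppose that $R$ is a $W(\bF_q)$-algebra. The Robba ring of $K$ over $R$ is then a product of factors permuted cyclically by $\varphi$, and we keep the factor given by $W(\bF_q)\to R$. Thus, for a closed interval $I$ of small positive radii, $\cR^I_R$ is the ring of Laurent series over $R$ converging for $v(X)\in I$. Radii and endpoints of intervals are taken to be rational.

Let $\phi$ be the power of $\varphi$ lifting the $q$-th power map. Fix an element $\gamma\neq 1$ of $\mathrm{Gal}(K(\mu_{p^\infty})/K)$ with $\chi(\gamma)\in 1+2p\bZ_p$ which acts trivially on $\bF_q[[\bar\pi_K]]/(\bar\pi_K^2)$. Both operators are $R$-linear, and at small radii we have $|\gamma(X)/X-1|<1$ and $|\phi(X)/X^q-1|<1$. The usual element $\pi$ satisfies $\gamma(1+\pi)=(1+\pi)^{\chi(\gamma)}$.

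Over a field $L$, put $S_r=\cR_L^{[r,r]}$. It is a principal ideal domain with the multiplicative norm $|\sum a_nX^n|_r=\max|a_n|p^{-nr}$. Let $H_r$ be its completed fraction field. A non-constant element of $S_r$ has finite fibers, while $\gamma$ has infinite orbits on the circle $v(X)=r$. Hence $S_r^{\gamma}=L$.

\subsection{Periods}

We use the following result of Berger-Colmez \cite{BerCol} (if $p\in R^\times$) and Bellovin \cite[Theorem 1.1]{Bel1} (in general). To a continuous representation $V$ of $G_K$ on a finite projective $R$-module, there is attached a vector bundle $D=D(V)$ on $\{0<v(X)\leq r_0\}$ for some $r_0>0$. It has commuting semilinear actions of $\phi$ and $\gamma$, and $\phi$ induces an isomorphism $\phi^*D\simeq D$ where defined. The modules $D$ and $V$ become equivariantly isomorphic over the perfect period ring. By the uniqueness of Tate-Sen descent, the construction is exact and commutes with tensor products and base change, up to decreasing $r_0$. The operator $\phi$ has a continuous $R$-linear left inverse $\psi$, which multiplies radii by $q$. A representation over an algebraically closed $L$, or over a sufficiently small disc over $L$, is a pull-back from a framed deformation space, and we define $D$ by base change.

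For a unit $\alpha$ of the coefficient ring, an \emph{$\alpha$-period} of $V$ is a section $e$ of $D$ satisfying
\[
\gamma(e)=e,\qquad \phi(e)=\alpha e.
\]
Since $e=\alpha\psi(e)$, this notion does not depend on $r_0$. Over a field, we say that $V$ \emph{has an $\alpha$-period} if it has a non-zero one. This property does not depend on the map $W(\bF_q)\to L$, and it passes to the semisimplification.

Given a closed interval $J$, the bundle $D$ becomes free on $J$ after shrinking. A basis defines maximum norms $\|\cdot\|_r$ at every point of $\cM(R)$. The norm of a fixed section is continuous in the point and in $r$, and its logarithm is convex in $r$. The matrix of $\phi$ and its inverse are bounded. Hence, if $r,qr\in J$, every non-zero $\alpha$-period at every point satisfies
\begin{equation}\label{Frob}
\log_p\|e\|_{qr}=\log_p\|e\|_r-v(\alpha)+O(1)
\end{equation}
with a uniform error.

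If $L$ is algebraically closed of characteristic zero, we also use the following facts from \cite{Ber}. Put $t=\log(1+\pi)$. The operator $\nabla=\log\gamma/\log\chi(\gamma)$ on $D$ is a derivation over $t\,d/dt$. The zeros of $t$ are simple. Those where $1+\pi$ has order $p^n$, which we call of level $n$, lie at a single radius, proportional to $p^{-n}$. They correspond to the embeddings $K(\mu_{p^n})\to L$ inducing on $W(\bF_q)$ the given map twisted by the $n$-th power of Frobenius. The residue of $\nabla$ at such a zero is the Sen operator of $V$ at the corresponding embedding of $K$.

The next lemma is the degree zero part of the finiteness theorems of \cite{KPX,Bel2}. We give a direct proof, valid also for $p=2$, based on the compactness idea of Kedlaya-Liu \cite{KL2}.

\begin{lem}\label{coherent}
Let $A$ be a pseudoaffinoid algebra or an affinoid algebra over $L$. Let $D=D(V)$ be a family over $A$ as above and $\alpha\in A^\times$. There is a finite $A$-module $Q$ such that, for every Banach $A$-algebra $B$, the module of $\alpha$-periods over $B$ is naturally $\mathrm{Hom}_A(Q,B)$.
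\end{lem}
\begin{proof}
The assertion is local, so we may assume that $D$ is free on $J'=[r/q^2,qr]$. Put $J=[r/q,r]$. By gluing the sections $\alpha^{-n}\phi^n(e)$, we identify periods with the $\gamma$-invariant elements $e\in D^J$ satisfying $\phi(e)=\alpha e$ at the radius $r/q$.

For any $e\in D^J$, add the part of non-negative degree of the Laurent expansion of $\alpha^{-1}\phi(e)$ to the part of negative degree of $\alpha\psi(e)$. The sum converges on $J'$. Restricting it to $J$ defines a compact operator $U$ on $D^J$, which fixes every period. Write $U=ij+U_1$, with $j:D^J\to A^m$, $i:A^m\to D^J$ and $\|U_1\|<1$. Then periods over $B$ correspond to those $y\in B^m$ for which $e=(1-U_1)^{-1}i(y)$ satisfies $j(e)=y$, $\gamma(e)=e$ and $\phi(e)=\alpha e$. Comparing Laurent coefficients, we obtain linear equations in $y$ with coefficients in $A$. They define the required quotient $Q$ of $A^m$.
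\end{proof}

\subsection{Inverting $\gamma-1$}

We say that $D$ has a \emph{gap} at $(z,r)$ if there is $c>0$ such that $\|(\gamma-1)e\|_r\geq c\|e\|_r$ for all $e\in D\otimes S_r$, where $S_r$ is formed over $\cH(z)$. The proof of the following lemma is modeled on the Frobenius descent of $p$-adic differential equations \cite{CD}.

\begin{lem}\label{invert}
Suppose that $D$ is free on $J$ and has a gap at $(z_0,r_1)$, with $r_1$ interior to $J$. After shrinking around $z_0$, there are a constant $C$ and a closed interval $I$ of positive length, as close to $r_1$ as we wish, with the following property. For every $L$-valued point and every $r\in I$, the operator $\gamma-1$ is bijective on $D\otimes S_r$ and on $D\otimes H_r$, with inverse of norm at most $C$.
\end{lem}
\begin{proof}
Let $S'_r\subseteq S_r$ be the subring of series in $X^{p^j}$, and $H'_r$ its completed fraction field. As $j\to\infty$, the quotient $\gamma(X^{p^j})/X^{p^j}$ tends to $1$ uniformly. Hence $|\gamma(f)-f|_r\leq\varepsilon_j|f|_r$ on $H'_r$, where $\varepsilon_j\to 0$ independently of the point and of $r\in J$.

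Multiplying the basis of $D$ by $1,X,\dots,X^{p^j-1}$, we get an orthogonal basis of $D\otimes S_r$ over $S'_r$, and of $D\otimes H_r$ over $H'_r$. Let $M$ be the $S'_r$-linear map which agrees with $\gamma-1$ on this basis. Its matrix has entries in $\cR_R^J$, independent of the point and of $r$. For a basis vector $b$ and $f\in H'_r$, we have $(\gamma-1-M)(fb)=(\gamma(f)-f)\gamma(b)$. So we can fix $j$ such that $\|\gamma-1-M\|<c/2$ everywhere.

At $(z_0,r_1)$, the map $M$ is bounded below by $c$. Therefore $\det M\neq0$ and $\|M^{-1}\|\leq 1/c$ there, the inverse being taken over $H'_{r_1}$. By Cramer's rule, $\|M^{-1}\|$ is continuous near $(z_0,r_1)$. The function $\det M$ has finitely many zeros over $z_0$. We can thus choose $I$ on which, over $z_0$, it has no zero and $\|M^{-1}\|<2/c$. The first condition says that one monomial of $\det M$ dominates strictly on $I$, so both conditions persist near $z_0$. Then $M$ is invertible over $S'_r$, and the geometric series inverts $\gamma-1$ with $C=2/c$.
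\end{proof}

\section{Modules of rank one}\label{SecChar}

Let $L$ be algebraically closed and $\eta:G_K\to L^\times$ a continuous character. In characteristic $p$, we call $\eta$ \emph{special} if $\eta(I_K)$ is finite. In characteristic zero, we call it special if, for every $\tau:K_0\to L$, the sum of its Sen weights at the embeddings of $K$ extending $\tau$ lies in $\bQ_p$.

\begin{prop}\label{gap}
If $\eta$ is not special, then $D(\eta)$ has a gap at arbitrarily small radii.
\end{prop}

\subsection{Proof in characteristic zero}

Suppose that there is no gap at any small radius. Take a closed interval of small radii whose interior contains the zeros of $t$ of $[K_0:\bQ_p]$ consecutive levels. Let $\bd$ be a basis of $D(\eta)$ on this interval, and write $\nabla\bd=b\bd$ and $\omega=b\,dt/t$.

Let $r$ be a radius in the interval at which $t$ has no zero. On $D(\eta)\otimes S_r$, the operator $\nabla$ is the product of $\gamma-1$ with a bounded operator. So there are Laurent polynomials $f_n\neq 0$ with $\|\nabla(f_n\bd)\|_r/|f_n|_r\to0$. This means that $\omega+df_n/f_n\to0$ in $H_r\,dX$. The residue of a rational differential, computed at radii slightly greater than $r$, extends continuously to $H_r\,dX$. It is an integer on each $df_n/f_n$. Hence the residue of $\omega$ at the radius $r$ lies in $\bZ_p$.

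Comparing radii on the two sides of the zeros of level $n$, we see that the sum of $b(x)$ over these zeros $x$ lies in $\bZ_p$. This sum is a positive integer multiple of the sum of the Sen weights above one embedding $\tau$ of $K_0$. Every $\tau$ occurs as $n$ varies. Thus $\eta$ is special. \qed

\subsection{Proof in characteristic $p$}

We show that there is a gap at every small radius $r$. Extend $\bF_q\to L$ to $\bar\bF_p\to L$, and scale the valuations of $\Cp$ and of its tilt $\Cp^\flat$ so that $v(\bar\pi_K)=r$. Put $\Omega=L\hat\otimes_{\bar\bF_p}\Cp^\flat$. The perfect period ring maps $I_K$-equivariantly to $\Omega$, and $S_r\to\Omega$ is isometric. Suppose that there is no gap. Then the comparison isomorphism gives an open subgroup $G\subseteq I_K$ and elements $f_n\in\Omega$ of norm one such that
\[
\eta(g)g(f_n)-f_n\to 0\quad\text{uniformly for }g\in G.
\]
We are free to shrink $G$.

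Let $\breve\bQ_p=W(\bar\bF_p)[1/p]$, and let $B$ be the completion of $W(\cO_L)[1/p,1/[u]]$ for the Gauss norm $|\sum[x_i]p^i|=\max|x_i||p|_{\Cp}^i$. The untilt over $\Cp$ of the perfectoid algebra $\Omega$ is $B\hat\otimes_{\breve\bQ_p}\Cp$, and $x^\sharp=[x]$ for $x\in L$ (see \cite[\S 5.3]{KL1} and \cite[\S 11.2]{SW}). The group $G$ acts on it through $\Cp$. The map $\sharp$ is multiplicative, equivariant and norm-preserving, and it is uniformly continuous on the unit ball. Therefore
\begin{equation}\label{untilt}
[\eta(g)]g(f_n^\sharp)-f_n^\sharp\to0\quad\text{uniformly for }g\in G.
\end{equation}

We now compute the Sen weight of $[\eta]$. Let $\lt:I_K\to\cO_K^\times$ be the Lubin-Tate character. By local class field theory, $\eta|_{I_K}=\eta_0\circ\lt$ for a character $\eta_0$ of $\cO_K^\times$. Choose a $\bQ_p$-basis $(a_i)$ of $K$ consisting of small elements, with dual basis $(a_i^\vee)$ for the trace form. Put
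\[
\ell_i=\log[\eta_0(\exp a_i)],\qquad \theta=\sum_i\ell_i\otimes a_i^\vee\in B_K:=B\otimes_{K_0}K.
\]

We claim that $\theta\neq0$. The elements $\ell_i$ lie in the Fr\'echet algebra $\mathbf B\subset B$ of Fargues-Fontaine \cite{FF} and satisfy $\varphi(\ell_i)=p\ell_i$. They are not all zero, since $\eta_0$ has infinite order and $\log[\cdot]$ is injective on the principal units of $L$. So the element $\sum\ell_i\otimes a_i^\vee$ of
\[
\mathbf B\otimes_{\bQ_p}K=\prod_{\tau:K_0\to\breve\bQ_p}\mathbf B\otimes_{\tau,K_0}K
\]
is non-zero. The automorphism $\varphi\otimes1$ multiplies it by $p$ and permutes the factors transitively. Hence all of its components are non-zero, and the claim follows.

For small $G$ we have
\[
\log[\eta(g)]=\sum_i\mathrm{Tr}_{K/\bQ_p}(a_i^\vee\log\lt(g))\,\ell_i.
\]
By Tate's theorem \cite[Chapter III, Appendix]{Ser}, the homomorphisms $\log\lt-\log\chi$ and $\sigma\circ\log\lt$, for embeddings $\sigma\neq\mathrm{id}$ of $K$, are coboundaries in $\Cp$ on an open subgroup. Thus
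\[
\log[\eta(g)]=\theta\log\chi(g)+(g-1)\beta
\]
for some $\beta\in B\otimes\Cp$. After subtracting an element of $B\otimes\bar\bQ_p$ from $\beta$ and shrinking $G$, we may assume that $\beta$ is small. By (\ref{untilt}), the elements $h_n=\exp(\beta)f_n^\sharp$, which have norm one, satisfy $\chi(g)^\theta g(h_n)-h_n\to0$ uniformly on $G$.

Let $M$ be the completion of the fixed field of $G$, and put $M_k=M(\mu_{p^k})$. In what follows, tensor products are over $K\breve\bQ_p$. By the Ax-Sen-Tate estimate, we may change $h_n$ by terms tending to zero and assume $h_n\in B_K\hat\otimes\hat M_\infty$. For large $k$, let $g\in G$ give a generator of $\mathrm{Gal}(M_\infty/M_k)$. Tate's normalized trace \cite[\S 3]{Tat} gives a decomposition $\hat M_\infty=M_k\oplus X_k$ such that $g-1$ is invertible on $X_k$, with inverse bounded independently of $k$. Put $\lambda=\chi(g)^\theta$. For large $k$ it is close to $1$, so that $\lambda g-1$ is invertible on $B_K\hat\otimes X_k$. On $B_K\otimes M_k$, this operator is multiplication by $\lambda-1\neq0$, which is bounded below because the Gauss norm on $B_K$ is multiplicative. This contradicts the existence of the $h_n$. \qed

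\section{Winding numbers of periods}\label{SecWind}

\subsection{Families of representations}

Let $\Sigma$ be a subset of $\cM(R)\times\Gm$, and let $\alpha$ be the coordinate of $\Gm$. By an \emph{index} on $\Sigma$ we mean a locally constant function $\bn:\Sigma\to\bZ$ such that $v(\alpha)$ is bounded on each fiber of $\bn$.

\begin{prop}\label{winding}
Let $V$ be a representation of rank two over $R$. Suppose that $\det V$ is not special at $z_0\in Z=\cM(R)$. After shrinking around $z_0$, there is a non-empty open interval $I$ such that the set
\[
Z^I=\{(z,\alpha)\in Z\times\Gm\mid V_z\text{ has an $\alpha$-period with no zero on }I\}
\]
is closed and carries an index. If $G_K$ acts on $V_{z_0}$ by scalars, we can arrange that $Z^I$ is empty.
\end{prop}
\begin{proof}
Apply Proposition \ref{gap} and Lemma \ref{invert} to $\det V^{-1}$. After shrinking, we get an interval $I_1$ and a constant $C\geq1$ as in that lemma. We may assume that $D=D(V)$ is free on an interval containing $q^{-1}I_1$ and $qI_1$. Let $\bd$ be the induced basis of $\det D$, and write $\gamma(\bd)=\delta\bd$. Applying the bound for $\det D^{-1}$ to $f^{-1}$, we obtain
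\begin{equation}\label{detgap}
\|f\|_r\leq C\|(\gamma-1)f\|_r\qquad(f\in\det D\otimes H_r,\ r\in I_1)
\end{equation}
at every point.

\emph{Step 1.} We claim that there is a constant $C_1$ with the following property. Let $e$ be a period over an algebraically closed field $L$ which has no zero on the circle of radius $r\in I_1$. Then
\begin{equation}\label{lower}
\|e(x)\|\geq\|e\|_r/C_1\quad\text{at every point $x$ of this circle}.
\end{equation}

Indeed, $e$ is unimodular over $S_r$, so there is $e''\in D\otimes S_r$ with $e\wedge e''=\bd$. Then $\gamma(e'')=\delta e''+be$ for some $b\in S_r$. The vector $e'=e''+ce$ satisfies $\gamma(e')=\delta e'$ if and only if
\[
(\gamma-1)(c\,\bd^{-1})=-b\delta^{-1}\bd^{-1}.
\]
So there is a unique $e'$ with $e\wedge e'=\bd$ and $\gamma(e')=\delta e'$, both over $S_r$ and over $H_r$. Over the field $H_r$ we may choose $e''$ of norm $\|e\|_r^{-1}$. For this choice, $\|be\|_r$ and hence $\|ce\|_r$ are bounded by a uniform multiple of $\|e\|_r^{-1}$. Thus $\|e'\|_r\leq C_1/\|e\|_r$ with a uniform $C_1$. Since $e'$ is holomorphic on the circle, we can evaluate $e\wedge e'=\bd$ at $x$, and we get (\ref{lower}).

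\emph{Step 2.} Take $r_1$ in the interior of $I_1$. If $D$ has a gap at $(z_0,r_1)$, then by Lemma \ref{invert} no point near $z_0$ has a period, and we are done. This is so if $V_{z_0}=\eta\oplus\eta$. Indeed, if $D(\eta)$ had no gap, the squares of its almost invariant vectors would violate (\ref{detgap}).

Suppose that $D$ has no gap at $(z_0,r_1)$, and put $\varepsilon=1/(4CC_1)$. Then there is a vector $a=(a_1,a_2)$ of Laurent polynomials over $\cH(z_0)$ satisfying
\[
\|(\gamma-1)a\|_r<\varepsilon\|a\|_r
\]
for $r=r_1$, and hence for $r$ near $r_1$. After permuting the coordinates, we can choose a closed interval $\bar I\subset I_1$ of such radii, with interior $I\neq\emptyset$, on which $a_1$ has no zero and $|a_2|_r<2|a_1|_r$. These are open conditions. After approximating the coefficients of $a$ and shrinking, we may assume that $a$ is defined over $R$ and that they hold at every point.

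Let $e=(e_1,e_2)$ be as in Step 1, with $r\in I$. We have $(\gamma-1)(a\wedge e)=((\gamma-1)a)\wedge e$. So (\ref{detgap}) gives
\[
|e_2-(a_2/a_1)e_1|_r\leq2C\varepsilon\|e\|_r<\|e\|_r/C_1.
\]
Combining this with (\ref{lower}), we obtain
\begin{equation}\label{unit}
|e_1(x)|\geq\|e\|_r/(2C_1)\quad\text{at every point $x$ of the circle}.
\end{equation}

\emph{Step 3.} By (\ref{unit}), a non-zero period $e$ has no zero on $I$ if and only if $|e_1|_r\geq\|e\|_r/(2C_1)$ on $I$ and $\log_p|e_1|_r$ is an affine function of $r\in I$. Let $Q$ be the coherent sheaf on $\mathbb{G}_{\mathrm{m},R}$ given by Lemma \ref{coherent}. The lines of periods are the points of $\mathbb P(Q)$, which is proper over $Z\times\Gm$, and the two conditions are closed on it. Hence $Z^I$ is closed.

At a point of $Z^I$, let $e$ be a period with no zero on $I$. Any other period $\tilde e$ satisfies $e\wedge\tilde e=0$ by (\ref{detgap}), and so it is a multiple of $e$ by an element of $S_r^\gamma=L$. We may therefore define $\bn$ to be the exponent of the monomial of $e_1$ which dominates on $I$. Moreover, $Q$ is cyclic near this point. So there is, locally, a period on the support of $Q$ which is non-zero at each point. Strict dominance of a monomial at a given radius is an open condition, so $\bn$ is locally constant.

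Finally, fix $r\in I$. By (\ref{unit}), the monomial of exponent $\bn$ shows that
\[
\|e\|_{r'}\geq p^{-\bn(r'-r)}\|e\|_r/(2C_1)\qquad(r'=qr,\ r/q).
\]
By (\ref{Frob}), we get
\[
(1-q^{-1})r\bn-O(1)\leq v(\alpha)\leq(q-1)r\bn+O(1).
\]
Thus $\bn$ is an index.
\end{proof}

\subsection{Families of determinants}

Let $R$ be any reduced pseudoaffinoid algebra, and let $T$ be a continuous two-dimensional determinant of $G_K$ over $R$. For $\xi\in\cM(R)$, let $V_\xi$ be the associated semisimple representation over a completed algebraic closure of $\cH(\xi)$. Let $\Sigma\subseteq\cM(R)\times\Gm$ be the set of $(\xi,\alpha)$ such that $V_\xi$ has an $\alpha$-period. Let $\Sigma^\circ\subseteq\Sigma$ be the subset where it has a nowhere vanishing one.

\begin{prop}\label{determinant}
The set $\Sigma$ is closed. If $\det V_{\xi_0}$ is not special, then after shrinking around $\xi_0$, the closure of $\Sigma^\circ$ carries an index.
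\end{prop}
\begin{proof}
We work near an arbitrary point $\xi_0$. We may pass to the reduction of a finite flat cover. Indeed, such a cover is open and closed, so an index upstairs gives one downstairs by taking the maximum on each fiber. In particular, we may assume that $R$ is a $W(\bF_q)$-algebra over which the residual determinant is split. Let $g_1,\dots,g_m$ generate $G_K$ topologically.

We first construct a pseudoaffinoid space $Z$ over $\cM(R)$, a representation $V$ over $Z$ with determinant $T$, and a point $z_0$ above $\xi_0$, with the following property:
\begin{quote}
$(*)$ Given a neighborhood of $z_0$, every $\xi$ sufficiently close to $\xi_0$ lies below a point of this neighborhood at which $V$ is isomorphic to $V_\xi$.
\end{quote}

Suppose that $V_{\xi_0}$ is not scalar. By Kolchin's theorem, some $g_0\in G_K$ has distinct eigenvalues on it. We may assume that these are given by $\lambda_1,\lambda_2\in R$ with $\lambda_1-\lambda_2\in R^\times$. Following Wiles \cite{Wil}, consider representations
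\[
\rho=\begin{pmatrix}a&b\\c&d\end{pmatrix}\quad\text{with determinant $T$ and }\rho(g_0)=\mathrm{diag}(\lambda_1,\lambda_2).
\]
Then $a(g)$, $d(g)$ and $b(g)c(g')$ are given by elements of $R$ depending only on $T$.

(i) If $V_{\xi_0}$ is irreducible, then some $b(g)c(g')$ is a unit near $\xi_0$. The normalization $b(g)=1$ defines a representation over $R$, and we take $Z=\cM(R)$.

(ii) If $V_{\xi_0}$ is a sum of two distinct characters, then every $b(g)c(g')$ vanishes at $\xi_0$. For small $\varepsilon\in p^{\bZ}$, let $Z_\varepsilon$ be the space of $\rho$ as above with $|b(g_i)|,|c(g_i)|\leq\varepsilon$ for all $i$, cut out in the framed deformation space over $R$. Let $z_0$ be the point $b=c=0$ above $\xi_0$. As $\varepsilon$ and $\cM(R)$ shrink, the $Z_\varepsilon$ form a basis of neighborhoods of $z_0$. Near $\xi_0$ we have $|b(g_i)c(g_j)|\leq\varepsilon^2$, so a diagonal conjugation gives $(*)$.

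(iii) If $V_{\xi_0}$ is scalar, we may assume that each $g_i$ has an eigenvalue $\lambda_i\in R$. Put $A_i=\rho(g_i)-\lambda_i$. Let $Z_\varepsilon$ be the space of $\rho$ with determinant $T$ and $\|A_i\|\leq\varepsilon$, and let $z_0$ be the point $A_i=0$. The quantities $\mathrm{tr}A_i$, $\det A_i$ and $\mathrm{tr}(A_iA_j)$ are elements of $R$ vanishing at $\xi_0$. So for $\xi$ near $\xi_0$ and $|y|=\varepsilon$, the same quantities for the operators $A_i/y$ on $V_\xi$ are integral. By the Cayley-Hamilton identity and its polarization, the algebra which these operators generate over the valuation ring is spanned by their ordered square-free monomials. It therefore preserves a lattice, which gives $(*)$.

By $(*)$, the set $\Sigma$ is locally the image of the support of the sheaf $Q$ on $Z\times\Gm$. The map to $\cM(R)\times\Gm$ is topologically proper, so $\Sigma$ is closed.

Now suppose that $\det V_{\xi_0}$ is not special, and apply Proposition \ref{winding} at $z_0$. After shrinking, the image of $Z^I$ is a closed set containing $\Sigma^\circ$. It remains to show that $\bn$ is constant on the fibers, for then it descends to an index on this image. In case (i) there is nothing to prove, and in case (iii) the set $Z^I$ is empty.

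In case (ii), take two $L$-valued points of $Z_\varepsilon^I$ above the same $(\xi,\alpha)$. If $V_\xi$ is irreducible, they are conjugate by a diagonal matrix. The diagonal conjugates lying in $Z_\varepsilon$ are parametrized by an annulus, which is connected and maps to $Z_\varepsilon^I$. If $V_\xi$ is reducible, then $b=0$ or $c=0$ at each of the two points. Multiplying the other off-diagonal entry by $y$, for $|y|\leq1$, gives a disc. It lies in $Z_\varepsilon^I$, since this set is closed and contains the punctured disc. Its center is the diagonal representation, which depends only on $\xi$. In both cases $\bn$ has the same value at the two points.
\end{proof}

\section{Punctured discs in characteristic zero}\label{SecDisc}

In this section $L$ is algebraically closed of characteristic zero and $v(p)=1$. Put $A=L\langle z\rangle$, $\cD=\Spv(A)$ and $\cD^\times=\cD\setminus\{0\}$. Like Diao-Liu \cite{DL}, we compare a period with its expansion at a zero of $t$. We conclude by estimating its growth at the puncture, which requires no hypothesis on the Sen weights.

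\begin{prop}\label{disc}
Let $V$ be a representation of rank two over $A$, and let $\alpha\in A$ have no zero on $\cD^\times$. If $V_z$ has an $\alpha(z)$-period for every $z\in\cD^\times(L)$, then $\alpha(0)\neq0$.
\end{prop}
\begin{proof}
Suppose that $\alpha$ vanishes to order $a\geq1$ at $0$, so that $v(\alpha(z))=a\,v(z)+O(1)$. After shrinking the disc, $V$ is a pull-back from an affinoid algebra $R$ over a finite extension of $\bQ_p$, and $D$ is free on $[r_1/q^2,qr_1]$ for some $r_1$. Let $\Xi$ be the finite set of zeros of $t$ with radius in $[r_1/q,r_1]$. Every embedding of $K$ arises from some $x\in\Xi$.

For $x\in\Xi$, put $y=X-x$ and expand $e=\sum e_ny^n$, where now the $e_n$ are vectors. The equation $\nabla e=0$ takes the form
\begin{equation}\label{recursion}
(n+\Theta_0)e_n=-\sum_{j=1}^n\Theta_je_{n-j},\qquad \Theta_j\in M_2(A),\quad\|\Theta_j\|\leq C^{j+1}.
\end{equation}
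Put $\Delta_n=\det(n+\Theta_0)$. Fix $k$ such that $\Delta_n(0)\neq0$ for all $n\geq k$ and all $x\in\Xi$. The solutions modulo $y^k$ form a direct summand $M_x$ of $A^{2k}$, of rank at most two. By Lemma \ref{coherent}, the $\alpha$-periods form a non-zero vector bundle $\mathcal P$ on $\cD^\times$, whose fibers inject into the spaces of periods at points. By the choice of $k$, truncation embeds $\mathcal P$ into $M_x\otimes\cO_{\cD^\times}$.

\emph{Step 1: some $M_x$ has rank one.} Suppose not. Then $\cD^\times$ maps to the Zariski closed subset of $\Spv(R)\times\Gm$ where there is a period and, for each $x\in\Xi$, there are two independent solutions modulo $y^k$. At a point of this set over a finite extension of $\bQ_p$, the Sen weights lie in $\{0,\dots,1-k\}$ and these solutions lift to formal ones. So the representation is de Rham. Weak admissibility then gives $v(\alpha)\leq k\,v(q)$. By the density of such points, the same bound holds at $L$-valued points. This contradicts $\alpha(0)=0$.

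Fix $x$ with $M_x=Am$, and let $r$ be its radius. Some $\Delta_{n_0}$ with $n_0<k$ vanishes identically, so $\Delta_n=(n-n_0)(n-\lambda)$ with $\lambda\in A$. For a non-zero vector $f$ of functions on $[r/q,qr]$ over any field, put
\[
\partial(f)=\frac{\log_p\|f\|_{qr}+q\log_p\|f\|_{r/q}}{q+1}-\log_p\|f\|_r.
\]
Convexity gives $\partial(f)\geq0$. Computing $\partial(y)$ and using (\ref{Frob}), we get
\begin{equation}\label{defect}
\partial(y^nf)\geq\frac{q-1}{q+1}rn,\qquad \partial(e)=\frac{q-1}{q+1}v(\alpha)+O(1)
\end{equation}
for every non-zero period $e$.

\emph{Step 2: a global period.} Write $\mathcal P=\cO(-\sum\mu_i[z_i])m$ with $\mu_i\geq 1$. Let $e$ generate $\mathcal P$ near $z_i$. The coefficients $e_n$ with $n<k$ vanish to order at least $\mu_i$ at $z_i$, but $e(z_i)\neq0$. By (\ref{recursion}), $n_i=\lambda(z_i)$ is an integer $\geq k$, the function $\lambda-n_i$ vanishes to order at least $\mu_i$ at $z_i$, and $y^{n_i}$ divides $e(z_i)$. In particular, $\lambda$ is not constant if some $z_i$ exists.

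By (\ref{defect}), we have $n_i=O(1+v(z_i))$. We also have $v(n_i-\lambda(0))\geq v(z_i)-O(1)$. So for large $s$, all the $z_i$ with $s\leq v(z_i)\leq s^2$ have the same $n_i$. The number of zeros of $\lambda-n$ on $\cD$ is bounded independently of $n$. Hence $\sum_{v(z_i)\leq s}\mu_i=O(\log\log s)$.

The product $P=\prod(1-z_i/z)^{\mu_i}$ converges on $\cD^\times$, and its Gauss norm on $v(z)=s$ satisfies $\log_p|P|_s=O(s\log\log s)$. Let $e$ be the period over $\cD^\times$ with truncation $Pm$. We write $\|e\|_{s,r'}$ for its Gauss norm on $v(z)=s$, $v(X)=r'$, and put $g(s)=\log_p\|e\|_{s,r}$.

\emph{Step 3: an upper bound.} Put $\beta(n)=\max_{k\leq j<n}v(j-\lambda(0))$. We have $\beta(n)\leq n$ for infinitely many $n$. Indeed, suppose that $\beta(n)>n$ is attained at $j_0$, and put $n'=\lceil\beta(n)\rceil$. Every $j<n'$ other than $j_0$ has $v(j-j_0)<\beta(n)$, so that $\beta(n')=\beta(n)\leq n'$.

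Take a large $n$ with $\beta(n)\leq n$, attained at $j_0$. Since $v(j-\lambda(0))\leq v(j-j_0)$ for the other $j$, we have $\sum_{k\leq j<n}|v(\Delta_j(0))|=O(n)$. Put $s=n/C_2$, where $C_2>a/r$ is a constant. As $|\Delta_j|_s\geq|\Delta_j(0)|$, the recursion (\ref{recursion}) gives
\[
\max_{j<n}\log_p\|e_j\|_s\leq\log_p|P|_s+O(s).
\]
Write $e=E+y^nf$ with $E=\sum_{j<n}e_jy^j$. If $\|E\|_{s,r'}<\|e\|_{s,r'}$ held for all three radii $r'=r/q,r,qr$, we would have $\partial(e)=\partial(y^nf)$, contrary to (\ref{defect}). So $\|e\|_{s,r'}\leq\max_{j<n}\|e_j\|_s$ for one of them. By (\ref{Frob}), we conclude that
\begin{equation}\label{upper}
g(s)\leq O(s\log\log s)\quad\text{along a sequence }s\to\infty.
\end{equation}

\emph{Step 4: a lower bound.} The function $\log_p\|e\|_{s,r'}$ is jointly convex in $(s,r')$, and
\[
(q+1)\cdot(s,r)=(qs,qr)+q\cdot(s/q,r/q).
\]
Together with (\ref{Frob}), this gives
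\[
(q+1)g(s)\leq g(qs)+q\,g(s/q)-a(q-1)s+O(1).
\]
Put $d_j=g(q^{j+1})/q^{j+1}-g(q^j)/q^j$. The inequality reads $qd_j\geq d_{j-1}+a(q-1)-o(1)$, so that $\liminf d_j\geq a$. Hence $g(q^j)\geq(a-o(1))jq^j$. Being convex, $g$ is then eventually increasing, and $g(s)\geq c\,s\log s$ for some $c>0$ and all large $s$. This contradicts (\ref{upper}).
\end{proof}

\section{Hilbert eigenvariety}\label{SecEV}

\subsection{Recollections}

We take the Hecke algebra to contain the operators $U_\frp$ for $\frp\mid p$ and those prime to $Np$. Operators at primes dividing $N$ may be included, as in \cite{Hat}. We give $\cE$ its reduced structure, which does not affect Theorem \ref{intromain}. We use the following known facts.

\begin{enumerate}
\item[(E1)] The space $\cE$ is pseudorigid. It is finite and torsion-free over $\cW^G$, locally on the source and the target. The weight and $U_p=\prod_\frp U_\frp^{e_\frp}$ define a finite morphism $\cE\to\cW^G\times\Gm$, and $\cO_\cE$ is generated over its target by Hecke operators. Its image is cut out by the Fredholm series of $U_p$, which has coefficients in $\Lambda$. The locus $\cE^\rig=\{p\neq0\}$ is the rigid eigenvariety \cite{AIP1,AIP2}.

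\item[(E2)] A point of algebraic weight whose slopes are small compared with the $k_\sigma$ comes from a classical cusp form of Iwahori level at $p$ \cite{Bij}. Consequently, every irreducible component of $\cE^\rig$ has a non-empty affinoid open subset in which such classical points, with all $k_\sigma\geq2$, are Zariski dense (see also \cite{Zhu}).

\item[(E3)] The Hecke operators have absolute value at most one. The Galois representations of the classical points interpolate to a continuous determinant $T$ over $\cE^\rig$ (see \cite[\S 5]{AIP1} and \cite[Example 2.32]{Che}). We normalize it using geometric Frobenius elements.

\item[(E4)] For $\frp\mid p$ and $K=F_\frp$, there is a twist $T_\frp$ of $T|_{G_K}$ by a character $G_K\to\Lambda^\times$ with the following property. At a classical point, it is the determinant of a semistable representation with Sen weights $\{0,1-k_\sigma\}$, whose determinant character on $I_K$ is $\chi\cdot(\kappa\circ\lt)^{-1}$, and for which $U_\frp$ is an eigenvalue of $\varphi^{f_\frp}$ on $D_{\mathrm{cris}}$. This is the local-global compatibility of \cite{Sai,Ski}, twisted by the character $\nu$ as in \cite{Zhu}.
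\end{enumerate}

By a rigid point we mean a point whose residue field is finite over $\bQ_p$. Since $\cO_\cE$ is $p$-torsion-free and pseudoaffinoid algebras are Jacobson, every non-empty open subset of $\cE$ contains a rigid point.

\subsection{Determinants and periods on the eigenvariety}

\begin{lem}\label{Galois}
The determinant $T$ extends to $\cE$, and so defines a morphism $\Pi:\cE\to\cX$.
\end{lem}
\begin{proof}
Only finitely many residual determinants occur in tame level $N$. Let $P$ be the product of their deformation rings, which is complete, Noetherian and semilocal. By the Chebotarev density theorem, finitely many traces and determinants of Frobenius elements define a map with dense image from a polynomial ring $P_0$ over $\bZ_p$ to $P$. Let $J\subset P_0$ be the inverse image of the radical.

For an affinoid open subset $\Spa(R)\subseteq\cE$, the corresponding Hecke operators define a map $P_0\to R^\circ$. For $h\in J$, the open subset $\{|h|\geq1\}$ has no rigid point, so it is empty. Hence the map extends continuously to the $J$-adic completion of $P_0$, which surjects onto $P$. The kernel of this surjection vanishes at all rigid points, so the map factors through $P$.
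\end{proof}

Fix $\frp\mid p$, and apply the preceding sections to $K=F_\frp$ and $T_\frp$. Put $\alpha_\frp=U_\frp^{[\bF_q:\bF_p]/f_\frp}$. By density, the formula of (E4) for $\det V_x$ on $I_K$ holds for all $x\in\cE$. Thus $\det V_x$ is special if and only if the weight of $x$ is special at $\frp$.

\begin{lem}\label{periods}
For every rank one point $x$ of $\cE$, the representation $V_x$ has an $\alpha_\frp(x)$-period. Every non-empty open subset of $\cE$ contains a rigid point at which there is a nowhere vanishing one.
\end{lem}
\begin{proof}
Let $\mathcal C$ be an irreducible component of $\cE^\rig$. The representation $V_x$ is not scalar at classical points. So $\mathcal C$ has a dense Zariski open subset $\mathcal C^\circ$ on which $V_x$ is everywhere irreducible, or everywhere a sum of two distinct characters. Etale locally on $\mathcal C^\circ$, there is a family of representations with fibers $V_x$. By Lemma \ref{coherent}, the existence of an $\alpha_\frp$-period is a Zariski closed condition on $\mathcal C^\circ$. So is the condition that $0$ is a Sen weight at every embedding. Both hold at classical points, by (E4) and the inclusion of $D_{\mathrm{cris}}$ into the $(\varphi,\Gamma)$-module for non-positive weights \cite{Ber}. By (E2), they hold on all of $\mathcal C^\circ$. The union of the $\mathcal C^\circ$ is dense in $\cE$, so the first assertion follows from the closedness in Proposition \ref{determinant}.

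By (E1), every non-empty open subset of $\cE$ contains a rigid point of some $\mathcal C^\circ$ at which no $k_\sigma$ is an integer. A non-zero period at this point is killed by $\nabla$, so it can vanish only at zeros of $t$. A zero of order $j\geq1$ would make $-j$ a Sen weight. But the Sen weights are $0$ and $1-k_\sigma$.
\end{proof}

\section{Properness}\label{SecMain}

\begin{thm}\label{finite}
Let $\xi\in\cX$ have non-special weight. Then $\xi$ has an affinoid open neighborhood $\cU$ such that $\Pi^{-1}(\cU)$ is a disjoint union of countably many open and closed subspaces, each finite over $\cU$.
\end{thm}
\begin{proof}
We may replace $\xi$ by its rank one generization, since the neighborhoods we construct contain all its specializations. If the formula of (E4) for the determinant on inertia fails at $\xi$ for some $\frp$, then $\Pi^{-1}(\cU)$ is empty for small $\cU$. Otherwise, Proposition \ref{determinant} applies to every $T_\frp$, and we take $\cU$ small enough for all of them.

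By Lemma \ref{periods}, the map $(\Pi,\alpha_\frp)$ sends the rank one points of $\Pi^{-1}(\cU)$ into the closure of $\Sigma^\circ$. The indices for all $\frp\mid p$ therefore divide $\Pi^{-1}(\cU)$ into countably many open and closed subspaces, on each of which $v(U_p)$ is bounded. Each of them is finite over $\cU\times\Gm$, by (E1) and the separatedness of $\cX\to\cW^G$. By the boundedness, it is finite over a closed disc over $\cU$ whose coordinate is topologically nilpotent on it. Hence it is finite over $\cU$.
\end{proof}

\begin{thm}\label{main}
Let $Y$ and $Y_0$ be as in Theorem \ref{intromain}. In any diagram (\ref{diagram}) such that $\Psi(Y_0)$ contains no degenerate weight, $\Phi$ extends uniquely to a morphism $Y\to\cE$ over $\Psi$.
\end{thm}
\begin{proof}
Uniqueness follows from separatedness, so we may assume that $Y$ is a connected affinoid. We use Riemann's extension theorem: on a normal rigid or pseudorigid space, bounded functions extend across a nowhere dense closed analytic subset \cite{Lut,Lou}. In particular, $Y\setminus Y_0$ is connected, and the functions $\Phi^*U_\frp$ extend to $Y$. So do the functions coming from the deformation ring. Those coming from its maximal ideal have absolute value less than one everywhere, since the locus where this fails is open and contained in $Y_0$. Thus $\Pi\circ\Phi$ extends to $Y\to\cX$.

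Suppose that some $\Phi^*U_\frp$ is not a unit on $Y$. Then it vanishes at a point $y\in Y_0$ corresponding to a maximal ideal.

If $y$ has characteristic $p$, its weight is not special. A small connected affinoid neighborhood $Y'$ of $y$ maps to a set $\cU$ as in Theorem \ref{finite}. Since $Y'\setminus Y_0$ is connected, $\Phi$ maps it into a single finite piece. So $\Phi^*U_\frp^{-1}$ is bounded on it and extends to $Y'$. This is a contradiction.

Suppose that $y$ has characteristic zero. After extending scalars, choose a curve through $y$ which is not contained in $Y_0$. Its normalization gives a map $\cD\to Y$ sending $0$ to $y$ and $\cD^\times$ into $Y\setminus Y_0$. The pull-back of $T_\frp$ comes from a semisimple representation over a finite extension of the fraction field of $\cO(\cD)$. By the non-degeneracy of the trace form, this representation has a stable lattice over the normalization of $\cO(\cD)$, on which the action is continuous. All but finitely many of its fibers are semisimple. Restrict it to a small disc around a point above $0$. By Lemma \ref{periods}, it satisfies the hypothesis of Proposition \ref{disc} with $\alpha=\alpha_\frp$. Hence $\alpha_\frp(y)\neq0$, which is again a contradiction.

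Therefore $(\Psi,\Phi^*U_p)$ is a morphism $Y\to\cW^G\times\Gm$. The pull-back of $\cE$ along it is finite over $Y$ and has a section over $Y\setminus Y_0$. The functions defining this section are integral over $\cO(Y)$, hence bounded, and so they extend to $Y$.
\end{proof}

Finally, we show that the degenerate weights must be excluded.

\begin{prop}\label{sharp}
Let $\cW'$ be a connected component of $\cW^G$ over which $\cE$ has an ordinary point. For every degenerate weight $y\in\cW'$, there is a diagram (\ref{diagram}), with $Y$ pseudorigid and $y\in\Psi(Y_0)$, such that $\Phi$ extends to no point of $Y_0$. If $N$ is sufficiently divisible, then $\cE$ has an ordinary point over every component.
\end{prop}
\begin{proof}
Suppose that $y$ is special at $\frp$. Choose an algebraic weight $y_1\in\cW'$ with all $k_\sigma$ large, defined over the ring of integers $\cO$ of a large finite extension of $\bQ_p$. Let $\Delta$ be the maximal torsion-free quotient of
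\[
\bigl((\cO_F\otimes\bZ_p)^\times\times\bZ_p^\times\bigr)/\{(x^2,\Nor_{F/\bQ}(x))\mid x\in\cO_{F_\frp}^\times\}.
\]
Twisting $y_1$ by characters of $\Delta$ gives a map $\Spa(\cO[[\Delta]])\to\Spa(\Lambda)$. Let $\mathcal B$ be the inverse image of $\cW^G$. The restriction of $\kappa$ to $\cO_{F_\frp}^\times$ is constant on $\mathcal B$. The image of $\mathcal B$ contains $y$, since principal units in characteristic $p$ are torsion-free. The algebraic weights with all $k_\sigma$ large are Zariski dense in a small polydisc of $\mathcal B$ around $y_1$.

By Hensel's lemma applied to the Fredholm series, the ordinary locus $\{|U_p|=1\}$ is finite and surjective over $\cW'$. Pull it back to $\mathcal B$, and let $Y$ be the normalization of an irreducible component which surjects onto $\mathcal B$. Put $Y_0=\{p=0\}$. The points of $Y$ above the algebraic weights just described are Zariski dense in $Y\setminus Y_0$. They are classical by (E2). They are old at $\frp$, since an ordinary form which is Steinberg at $\frp$ has weight two there.

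Fix a uniformizer $\varpi$ of $F_\frp$, and let $g\in G_{F_\frp}$ be a geometric Frobenius element corresponding to it under class field theory. At each of these points, the other $\frp$-stabilization has the same Hecke eigenvalues, except that $U_\frp$ is replaced by
\[
U'_\frp=c\cdot\det V(g)\cdot U_\frp^{-1},\qquad c=\prod_{\sigma\mid\frp}\sigma(\varpi)^{k_\sigma-1}\in\cO.
\]
This formula defines a function on $Y$ whose zero set is $Y_0$. By (E1), the locus in $Y\setminus Y_0$ over which the modified eigensystem defines a morphism to $\cE$ is a closed analytic subspace. It contains a Zariski dense set of points, so we obtain $\Phi:Y\setminus Y_0\to\cE$. Since $U_\frp$ is invertible on $\cE$ and $\Phi^*U_\frp=U'_\frp$, this morphism extends to no point of $Y_0$.

For the last assertion, take a CM quadratic extension of $F$ in which all primes above $p$ split. Each of the finitely many components of $\cW^G$ contains an algebraic weight with all $k_\sigma\geq2$. A Hecke character of the corresponding infinity type, with conductor prime to $p$, induces a cusp form with an ordinary $p$-stabilization. It suffices to take $N$ divisible by the levels of these forms.
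\end{proof}

\end{document}
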